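# Homological mirror symmetry for K3 surfaces with irrational Kähler class

Claude

*Autonomous unpublished manuscript*

**Abstract.** Seidel proved homological mirror symmetry for the quartic surface, and Hacking and Keating extended it to all K3 surfaces with integral Kähler class. Their mirrors have Picard rank 19. We remove the integrality hypothesis: homological mirror symmetry holds for every Kähler class for which lattice theory predicts a projective mirror K3 surface. The mirror is the generic member of the corresponding lattice-polarised family, and every Picard rank from 1 to 19 occurs.

## 1. Introduction

A *Kähler K3 surface* will mean a symplectic manifold $(X,\omega)$ symplectomorphic to a complex K3 surface with a Kähler form. Put
$$\kappa=[\omega],\qquad N=\kappa^\perp\cap H^2(X;\mathbb Z),\qquad M=N^\perp\subset H^2(X;\mathbb Z).$$
The class of every oriented Lagrangian lies in $N$. A *root* is a vector of square $-2$. Let $\Lambda$ be the Novikov field of series $\sum a_iq^{\lambda_i}$ with $a_i\in\mathbb C$ and real exponents $\lambda_i\to+\infty$. Let $D^\pi\mathcal F(X,\omega)$ be the split-closed derived Fukaya category over $\Lambda$.

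For a projective K3 surface $Y$ over $\Lambda$, the numerical Grothendieck group with its Mukai pairing is $N(Y)=U\oplus\operatorname{Pic}Y$, where $U$ is the even unimodular lattice of signature $(1,1)$. Mirror symmetry should identify $N$ with $N(Y)$ ([D], [SS2, §2]). So a projective mirror K3 surface is expected exactly when
$$N\cong U\oplus P,\qquad P\text{ of signature }(1,\rho-1),\quad 1\le\rho\le 19.\tag{$*$}$$
Here $\rho=19$ if and only if $\kappa$ is a real multiple of an integral class.

**Previous results.**

* Seidel [S1] treated the quartic surface.
* Hacking and Keating [HK] treated all integral Kähler classes, that is, the whole case $\rho=19$. They leave more general Kähler forms, and mirrors of lower Picard rank, to future work [HK, §1.2].
* For $\rho<19$, the cases known to me are due to Sheridan and Smith [SS1], with arithmetic refinements in [GHHPS]. They concern the finitely many K3 families of Greene–Plesser type, with Kähler classes restricted from the ambient toric variety. They include mirrors of Picard rank one and degree 2 or 4.

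We prove the statement for all classes satisfying $(*)$. Write $m(Y)$ for the least transcendence degree over $\mathbb C$ of an algebraically closed field of definition of $Y$.

**Theorem A.** *Let $(X,\omega)$ be a Kähler K3 surface satisfying $(*)$. There are a projective K3 surface $Y$ over $\Lambda$ and a $\Lambda$-linear equivalence*
$$D^\pi\mathcal F(X,\omega)\simeq D^b\mathrm{Coh}(Y),$$
*induced by an $A_\infty$ quasi-equivalence, with the following properties.*

*(a) There is an isometry $N\cong N(Y)$ sending the class of each Lagrangian brane to the Mukai vector of its mirror. Moreover $\operatorname{Pic}Y\cong P$.*

*(b) $m(Y)=20-\rho$.*

Dolgachev's moduli space of $P$-polarised K3 surfaces has dimension $20-\rho$. So $Y$ is the geometric generic member of that family, pulled back along a $\mathbb C$-linear embedding $\psi$ of its ground field into $\Lambda$. Hypothesis $(*)$ is necessary for (a), so the theorem is optimal in this form.

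Every lattice $P$ of signature $(1,\rho-1)$ that embeds primitively in $U^2\oplus E_8(-1)^2$ occurs: take $\kappa$ very general of positive square in $(U\oplus P)^\perp_{\mathbb R}$. For example, for every $d\geq 1$, the derived category of the generic K3 surface of degree $2d$ is a Fukaya category.

The proof uses a generation theorem which holds under a weaker hypothesis.

**Theorem B.** *Let $(X,\omega)$ be a Kähler K3 surface such that $N$ has signature $(2,\rho)$ and contains a root. Then $D^\pi\mathcal F(X,\omega)$ is split-generated by finitely many Lagrangian spheres.*

**What is not proved.** As in [S1] and [HK], the mirror map $\psi$ is not computed. Unlike theirs, our $\psi$ is only produced as an abstract field embedding. The theorem of [HK] is an input and is not reproved.

**Method and credit.** We move $\omega$ slightly so that the rank of $N$ rises by one, and argue by induction. Fukaya's trick [F] puts the two Fukaya categories in one family. The difficulty is that split-generation does not pass from a special fibre to the generic fibre. Vanishing of cohomology does pass, and Seidel's negativity argument [S1, §§7, 9] derives generation from vanishing.

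The main new ingredient is Proposition 3.1. It produces the required product of Dehn twists without a pencil, using hyperkähler rotation and a hyperbolic pentagon. The deformation step follows the versality method of [S1]. The use of liftable objects to exclude noncommutative deformations appears in [HK], and the use of a copy of $U$ to recognise a K3 surface appears in [AT].

## 2. Conventions and quoted results

The field $\Lambda$ is algebraically closed. Its cardinality, and its transcendence degree over $\mathbb C$, are those of the continuum.

We use Seidel's Fukaya category [S1, §8], with coefficients in $\Lambda$ and without rationality conditions; see also [SS1, §2.5]. A *brane* is a closed connected Lagrangian $K$ with a grading, a spin structure, and an almost complex structure $J_K$ that has no nonconstant holomorphic spheres or discs with boundary on $K$.

We allow tame almost complex structures. The Floer theory of [S1, §§8–9] needs compatibility only for positivity of energy, so it is unaffected. The spheres in Theorem B may be given compatible structures, so our theorems hold in either convention.

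Given a compatible almost complex structure and a complex volume form $\Omega$, a *grading* of a symplectomorphism $\varphi$ is a continuous function $g$ on the bundle of Lagrangian planes with
$$\Omega(D\varphi\,\ell)/\Omega(\ell)\in\mathbb R\,e^{i\pi g(\ell)}.$$
Gradings add under composition. For a Lagrangian sphere $L$, let $\tau_L$ be the Dehn twist with its canonical grading, and let $T_L$ be the algebraic twist. We use the following facts.

**(F1)** $HF^*(K,K)=H^*(K;\Lambda)$ and $\chi(K,K')=-[K]\cdot[K']$. A graded Hamiltonian isotopy, carrying $J_K$ along, preserves the isomorphism class of $K$. The index of a transverse intersection point differs from the difference of the gradings by at most 2 [S1, §8 and Lemma 6.11].

**(F2)** Suppose $\kappa$ is rational. Call $K$ *rational* if $\omega$ has rational periods on $H_2(X,K)$. The isomorphism class of a sphere $L$ does not depend on $J_L$, and $\tau_LK\cong T_LK$ for rational $K$ [S1, Lemma 8.14 and Proposition 9.4].

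**(F3)** Consider a split-closed triangulated category with finite-dimensional $\operatorname{Hom}^*$, and put $\Phi=T_{E_1}\cdots T_{E_m}$. If $\operatorname{Hom}^0(G,\Phi^dG)=0$ for some $d$, then $G$ is split-generated by the $E_i$ [S1, Lemma 2.8].

**Theorem 2.1** (Hacking–Keating [HK, Theorem 1.2 and §1.3]). *Let $\kappa$ be integral and primitive, with $\kappa^2=2n$. The split-closed Fukaya category of $(X,\omega)$ over $\mathbb C((q))$ is quasi-equivalent to the derived category of a projective K3 surface over $\mathbb C((q))$. Up to reparametrisation, this surface is the generic fibre, at a cusp, of the one-dimensional Dolgachev family with Picard lattice $U\oplus E_8(-1)^2\oplus\langle-2n\rangle$.*

**Definition.** A sequence $(L_1,\dots,L_m)$ of Lagrangian spheres is *definite* if $\tau_{L_1}\cdots\tau_{L_m}$ is isotopic, through graded symplectomorphisms, to one whose grading is nowhere zero.

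Such a grading has constant sign and is bounded away from zero. Its sign will not matter.

From now on, $N$ has signature $(2,\rho)$ and contains a root.

## 3. A definite sequence of spheres

**Proposition 3.1.** *Every root of $N$ is the class of a Lagrangian sphere, and $(X,\omega)$ contains a definite sequence.*

In this section we rescale so that $\kappa^2=1$.

### 3.1 Monodromy

Marked K3 surfaces with Kähler class $\kappa$ have a fine moduli space. It is the period domain of $\kappa^\perp$, minus the hyperplanes $\delta^\perp$ for roots $\delta\in N$. These hyperplanes are locally finite, and the moduli space has two connected components. See [BHPV, VIII.12–14] and [SS2, §3].

Let $\mathcal Q$ be the component of
$$\{\Omega\in N_{\mathbb C}:\ \Omega^2=0,\ \Omega\cdot\bar\Omega=2\}$$
whose image lies in the same component of the period domain as the period of $X$. Put $\mathcal D=\mathcal Q/S^1$, and let $\mathcal Q^\circ\subset\mathcal Q$ be the complement of the root hyperplanes.

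Each $\Omega\in\mathcal Q^\circ$ gives a marked K3 surface $X_\Omega$, with a holomorphic two-form of class $\Omega$ and a Ricci-flat Kähler form of class $\kappa$. By Moser's theorem, $X_\Omega$ is symplectomorphic to $(X,\omega)$, compatibly with markings. A path in $\mathcal Q^\circ$ gives an isotopy class of symplectomorphisms between its end fibres, graded by continuity from zero.

The group $W$ generated by the reflections $s_\delta$ in roots of $N$ fixes $\kappa$ and acts on $\mathcal Q^\circ$. By the Torelli theorem, each $w\in W$ identifies $X_\Omega$ with $X_{w\Omega}$, preserving both forms. Thus an element $w$ and a path from $\Omega_0$ to $w\Omega_0$ define a graded *monodromy* of $X_{\Omega_0}$. It depends only on the homotopy class of the path, and concatenation corresponds to composition.

Let $p\in\mathcal Q$ lie on exactly one root hyperplane $\delta^\perp$. A *half-meridian* is a path from $\Omega_0$ to $s_\delta\Omega_0$ made of three pieces:

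1. a path $c$ in $\mathcal Q^\circ$ to a point $\Omega$ near $p$;
2. a short path from $\Omega$ to $s_\delta\Omega$, along which the argument of the pairing with $\delta$ increases by $\pi$;
3. the reverse of $s_\delta c$.

A positively oriented meridian of $\delta^\perp$ is the square of a half-meridian.

**Lemma 3.2.** *The monodromy of a half-meridian is $\tau_L$, for a Lagrangian sphere $L$ of class $\pm\delta$.*

*Proof.* This is the Picard–Lefschetz theorem; compare [SS2, §3]. We recall why irrationality of $\kappa$ is harmless.

Choose a marked K3 surface of period $p$ on which $\kappa$ is nef. Exactly one irreducible curve is orthogonal to $\kappa$, and it is a $(-2)$-curve of class $\pm\delta$. Contract it to a node. Rational classes in $M_{\mathbb Q}$ near $\kappa$ are ample on the nodal surface, and $\kappa$ is a positive combination of them.

The deformation space of the nodal surface is the quotient by $s_\delta$ of that of its resolution [BW]. So an $s_\delta$-invariant holomorphic disc in $\mathcal D$, transverse to $\delta^\perp$, descends to a Lefschetz degeneration over which $M$ remains algebraic. A positive combination of Fubini–Study forms, plus a form from the base, is a Kähler form on the total space with fibre class $\kappa$.

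A small positive circle in the base, together with the periods of a generator of the relative canonical bundle, lifts to the path in item 2. The graded Picard–Lefschetz formula [S1, §6] now applies. ∎

A general point of $\delta^\perp\cap\mathcal D$ lies on no other root hyperplane. This proves the first assertion of Proposition 3.1.

### 3.2 A hyperbolic plane in the period domain

Fix a root $\delta_0$. Choose a rational positive definite two-plane in $\delta_0^\perp\subset N_{\mathbb R}$ that is orthogonal to no vector of square $-2$ or $-6$ in $N\cap\delta_0^\perp$. This excludes only a locally finite union of proper submanifolds of the space of positive planes. Let $N_1$ be the real span of this plane and $\delta_0$. It is a rational subspace of signature $(2,1)$, and
$$\text{no vector of }N\text{ of square }-2\text{ or }-6\text{ is orthogonal to }N_1.\tag{1}$$

Let $\mathbb H$ be one sheet of $\{x\in N_1:x^2=-1\}$, with its metric of curvature $-1$. Sending $x$ to the positive plane $T_x\mathbb H=x^\perp\cap N_1$ embeds $\mathbb H$ in $\mathcal D$ as a complex curve. Give $\mathbb H$ the complex orientation.

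The points of $\mathcal Q$ over $x$ are the vectors $u+iv$, where $(u,v)$ is an orthonormal frame of $T_x\mathbb H$ of a fixed orientation. Call a path in $\mathcal Q|_{\mathbb H}$ *horizontal* if the frame is parallel for the Levi-Civita connection.

A *hole* is a point of $\mathbb H$ lying on a root hyperplane. By (1), the holes form a closed discrete set. A *centre* is a point $\delta/\sqrt2\in\mathbb H$, where $\delta\in N\cap N_1$ is a root. Every centre is a hole. Centres exist, and the orthogonal group of $N\cap N_1$ is a lattice in $O(2,1)$. Hence centres accumulate at every point of $\partial\mathbb H$.

**Lemma 3.3.** *A centre $p=\delta/\sqrt2$ lies on no root hyperplane other than $\delta^\perp$. If $\Omega(s)$ is a horizontal lift of a geodesic passing through $p$ at $s=0$, then $s_\delta\Omega(s)=\Omega(-s)$.*

*Proof.* Let $\delta'\ne\pm\delta$ be a root orthogonal to $T_p\mathbb H$. The span of $\delta$ and $\delta'$ is negative definite, so after changing sign $\delta'\cdot\delta\in\{0,1\}$. In the first case $\delta'$ is orthogonal to $N_1$. In the second case $2\delta'+\delta$ is orthogonal to $N_1$ and has square $-6$. Both contradict (1).

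Write the geodesic as $x(s)=\cosh(s)p+\sinh(s)e$. Its unit normal $\nu$ is a constant vector, and $(x'(s),\nu)$ is a parallel frame. The reflection $s_\delta$ negates $p$ and fixes $e$ and $\nu$. So it sends $(x'(s),\nu)$ to $(x'(-s),\nu)$. ∎

The next estimate does not depend on the length of the segment.

**Lemma 3.4.** *Transport along a horizontal lift of a geodesic segment without holes has a representative whose grading takes values in $(-1,1)$.*

*Proof.* Multiplying the whole lift by a constant phase changes neither the transport nor its grading. So we may assume that $\Omega(s)=x'(s)+i\nu$, with $\nu$ constant.

On the initial surface, let $\omega$ be the Ricci-flat form and $\alpha_0+i\beta$ the holomorphic two-form. Hyperkähler rotation gives a complex structure $I$ with holomorphic two-form $\beta+i\omega$ and Kähler form $\alpha_0$.

The classes $x'(s)$ have square 1 and type $(1,1)$ for $I$. None is orthogonal to a root of the Picard lattice of $I$. Indeed, such a root would be orthogonal to $\kappa$, $\nu$ and $x'(s)$, making $x(s)$ a hole. The Kähler cone of $I$ is a connected component of the positive cone minus the root hyperplanes, so it contains every $x'(s)$.

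By Yau's theorem, there is a smooth family of $I$-Kähler forms $\alpha_s$ in these classes with $\alpha_s^2=\beta^2=\omega^2$. Each $(\omega,\alpha_s,\beta)$ is a hyperkähler triple. So $\alpha_s+i\beta$ defines a complex structure for which $\omega$ is Ricci-flat Kähler. By the Torelli theorem, this family is the family $X_{\Omega(s)}$.

In this model the symplectic form is constant, so transport is represented by the identity map. For an oriented Lagrangian plane $\ell$, the number $(\alpha_s+i\beta)(\ell)$ is nonzero and has constant imaginary part. Its argument therefore changes by less than $\pi$. ∎

### 3.3 End of the proof of Proposition 3.1

Choose distinct points $\xi_0,\dots,\xi_4\in\partial\mathbb H$ in clockwise order. Choose $z_0\in\mathbb H$ near $\xi_0$. For $i=1,2,3$ in turn, choose a centre $p_i$ so near $\xi_i$ that the image $z_i$ of $z_{i-1}$ under the half-turn about $p_i$ is near $\xi_i$. Finally choose $z_4$ near $\xi_4$.

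An ideal pentagon has area $3\pi$. We may therefore arrange that $z_0,\dots,z_4$ span a convex pentagon $\Pi$ with
$$\operatorname{Area}(\Pi)>2\pi.$$
For $i\le3$, the point $p_i$ is the midpoint of $[z_{i-1},z_i]$. Perturb $z_0$, and with it $z_1,z_2,z_3$, and then perturb $z_4$. We can arrange that $p_1,p_2,p_3$ are the only holes on $\partial\Pi$, since this only requires avoiding countably many geodesics.

Let $\lambda$ be the boundary path $z_0z_1z_2z_3$, and let $\mu$ be the boundary path $z_0z_4z_3$. Choose a section $\mathbf s$ of $\mathcal Q|_\Pi$ that is horizontal over $\lambda$, and put $\Omega_0=\mathbf s(z_0)$. Write $s_i$ for the reflection belonging to $p_i$. By Lemma 3.3, $\mathbf s(z_3)=w\Omega_0$ with $w=s_3s_2s_1$. We compute the monodromy of $\mathbf s(\mu)$ and $w$ in two ways.

*It is a product of Dehn twists.* Modify $\lambda$ by going around each $p_i$ along a small semicircle inside $\Pi$, and call the result $\lambda'$. Since $\lambda$ runs clockwise around $\Pi$, these semicircles run anticlockwise around the $p_i$. By Lemma 3.3, $\mathbf s(\lambda')$ is a concatenation of three half-meridians.

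The loop $\mu\lambda'^{-1}$ is the positively oriented boundary of a disc in $\mathbb H$. So it is a product of conjugates of small positive loops around holes. Each small loop bounds a holomorphic disc in $\mathcal D$. Perturb that disc holomorphically so that it meets the root hyperplanes transversally, at points lying on only one of them. All these intersections are positive.

Thus $\mathbf s(\mu\lambda'^{-1})$ is a product of positive meridians, and $\mathbf s(\mu)$ is a product of half-meridians. By Lemma 3.2, its monodromy is $\tau_{L_1}\cdots\tau_{L_m}$ for some spheres $L_i$.

*It has a nowhere zero grading.* By Gauss–Bonnet, $\mathbf s(\mu)$ is homotopic rel endpoints to the horizontal lift of $\mu$, followed by a rotation of the fibre circle through $\pm\operatorname{Area}(\Pi)$. This homotopy lies over $\mu$, hence in $\mathcal Q^\circ$.

The rotation contributes the constant $\pm\operatorname{Area}(\Pi)/\pi$ to the grading, and this has absolute value greater than 2. The horizontal lift consists of two geodesic segments. By Lemma 3.4 it contributes a function with values in $(-2,2)$. The sum is nowhere zero. ∎

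## 4. Varying the symplectic form

Let $K_1,\dots,K_n$ be branes in *general position*, meaning that they are pairwise transverse and have no triple points. By (F1), any finite collection is isomorphic to one in general position. The next lemma is a form of Fukaya's trick.

**Lemma 4.1.** *There are a neighbourhood $V$ of $\bigcup K_i$, a finitely generated subgroup $\Gamma\subset\mathbb R$, and a neighbourhood $\mathcal B\subset\operatorname{Hom}(\Gamma,\mathbb R)$ of the inclusion $a$, with the following properties.*

*(i) There are symplectic forms $\omega_b$, depending affinely on $b\in\mathcal B$, with $\omega_a=\omega$ and $\omega_b=\omega$ on $V$. The map $b\mapsto[\omega_b]$ is the restriction of a linear surjection onto $M_{\mathbb R}$. If $b(\Gamma)\subset\mathbb Q$, then $[\omega_b]$ and all the $K_i$ are rational.*

*(ii) Let $R$ be the ring of formal sums $\sum_{\gamma\in\Gamma}c_\gamma z^\gamma$, with $c_\gamma\in\mathbb C$, such that for every $b\in\mathcal B$ and every constant $C$, only finitely many nonzero terms have $b(\gamma)\le C$. Define $\mathrm{ev}_b:R\to\Lambda$ by $z^\gamma\mapsto q^{b(\gamma)}$. There is an $A_\infty$ category $\mathcal A$ over $R$, with free morphism modules of finite rank, such that for every $b\in\mathcal B$ the category $\mathcal A\otimes_{\mathrm{ev}_b}\Lambda$ is a model for the full subcategory of $\mathcal F(X,\omega_b)$ on the $K_i$.*

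*Proof.* Let $\bar V$ be a compact regular neighbourhood of $\bigcup K_i$, with interior $V$. Then $H^2(\bar V)=\bigoplus H^2(K_i)$, and $H^1(\bar V)\to\bigoplus H^1(K_i)$ is onto. So $\omega|_{\bar V}$ has a primitive $\theta$ whose restriction to each $K_i$ is exact. Let $\Gamma$ be the image of
$$\gamma:H_2(X,\bar V;\mathbb Z)\to\mathbb R,\qquad \gamma(u)=\int_u\omega-\int_{\partial u}\theta .$$
For $c\in\operatorname{Hom}(\Gamma,\mathbb R)$, represent $c\circ\gamma\in H^2(X,\bar V;\mathbb R)$ by a closed form $\eta_c$ that vanishes on $\bar V$ and depends linearly on $c$. Put $\omega_b=\omega+\eta_{b-a}$.

The relative periods of $(\omega_b,\theta)$ are $b\circ\gamma$. The kernel of $\gamma$ on $H_2(X;\mathbb Z)$ is $N$. This proves (i), for $\mathcal B$ small.

For (ii), choose the Floer and perturbation data for $\omega$ subject to two restrictions.

* All Hamiltonian terms are supported in $V$. This leaves enough freedom for transversality, because every polygon maps a neighbourhood of its boundary into $V$.
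* All almost complex structures are uniformly tame. The Cayley transform identifies the tame structures at each point with an open ball. Work in a slightly smaller concentric ball containing the finitely many $J_{K_i}$. This condition is open and convex, so consistent generic choices exist.

After shrinking $\mathcal B$, every $\omega_b$ tames all these structures. The Hamiltonian vector fields do not depend on $b$. So the same oriented moduli spaces define the Fukaya subcategory for every $\omega_b$.

A polygon $u$ has its boundary and its asymptotic chords in $V$, so $\gamma(u)\in\Gamma$ is defined. By Stokes' theorem, its topological energy for $\omega_b$ is $b(\gamma(u))$, plus a term attached to its output chord, minus the corresponding terms for its input chords. Rescaling the generators by powers of $q$ removes these terms. Define $\mathcal A$ by counting $u$ with weight $\pm z^{\gamma(u)}$.

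It remains to check convergence. Let $e(u)$ be the geometric energy for $\omega$. Among the polygons contributing to a fixed structure constant, $|\gamma(u)-e(u)|$ is bounded by some constant $C_0$, because the curvature term is bounded [S1, §8]. Where $\eta_{b-a}\ne0$, the equation has no Hamiltonian term. So uniform tameness gives
$$\Big|\int u^*\eta_{b-a}\Big|\le \tfrac12\,e(u)$$
for all polygons $u$, once $\mathcal B$ is small. Hence $b(\gamma(u))\ge e(u)/2-C_0$. By Gromov compactness, the structure constants lie in $R$. The $A_\infty$ relations hold because $\mathrm{ev}_a$ is injective. ∎

**Lemma 4.2.** *After shrinking $\mathcal B$, every $(X,\omega_b)$ is a Kähler K3 surface, and a given definite sequence among the $K_i$ is definite for every $\omega_b$.*

*Proof.* Identify $(X,\omega)$ with some $X_\Omega$, so that $M_{\mathbb R}\subset H^{1,1}$. For $b$ near $a$, the sum of $\omega$ and the harmonic representative of $[\eta_{b-a}]$ is a Kähler form. Moser's theorem identifies it with $\omega_b$.

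Choose the Dehn twists to be supported in $V$. Their product $\varphi_0$ then preserves every $\omega_b$. Let $\varphi_s$ be a graded $\omega$-symplectic isotopy from $\varphi_0$ to a map $\varphi_1$ with nowhere zero grading.

The forms $\varphi_s^*\omega_b$ are cohomologous, equal $\omega_b$ at $s=0$, and tend smoothly to $\omega$ as $b\to a$. Moser's argument gives an isotopy $\chi_s$ with $\chi_0=\mathrm{id}$ such that $\varphi_s\chi_s$ preserves $\omega_b$. Moreover $\chi_s\to\mathrm{id}$ in $C^1$ as $b\to a$.

Choose compatible almost complex structures and volume forms continuously in $b$. Then the grading of $\varphi_1\chi_1$ converges uniformly to that of $\varphi_1$, so it is nowhere zero for $b$ near $a$. ∎

**Proposition 4.3.** *Let $(L_1,\dots,L_m)$ be definite, and put $\Phi=T_{L_1}\cdots T_{L_m}$. For all $K,K'\in D^\pi\mathcal F(X,\omega)$ and all $i\in\mathbb Z$,*
$$\operatorname{Hom}^i(K,\Phi^dK')=0\quad\text{for }d\gg0 .$$

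*Proof.* The assertion is stable under shifts, cones and summands, so we may assume that $K$ and $K'$ are branes. Put $L_1,\dots,L_m,K,K'$ in general position and apply Lemmas 4.1 and 4.2. Choose $b\in\mathcal B$ with rational values.

By (F1) and (F2), in $\mathcal F(X,\omega_b)$ we have $\Phi^dK'\cong\varphi^dK'$, where $\varphi$ has nowhere zero grading. Here we use that symplectic isotopies of $X$ are Hamiltonian. The grading of $\varphi^dK'$ tends uniformly to $+\infty$ or to $-\infty$. By the index estimate in (F1), the assertion holds for $\omega_b$.

The twist of an $A_\infty$ module $\mathcal M$ along an object $L$ is given by an explicit formula [S2, §5a], with underlying spaces
$$(\mathcal T_L\mathcal M)(-)=\mathcal M(L)\otimes\hom(-,L)[1]\ \oplus\ \mathcal M(-).$$
This formula makes sense over $R$ and commutes with base change. Apply it repeatedly to the Yoneda module of $K'$, and evaluate at $K$. We obtain a finite free complex over $R$ whose specialisation at any $b'\in\mathcal B$ computes $\operatorname{Hom}^*(K,\Phi^dK')$ for $\omega_{b'}$.

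Since $\mathrm{ev}_a$ is injective, a matrix over $R$ has at least as large a rank under $\mathrm{ev}_a$ as under $\mathrm{ev}_b$. So vanishing of $H^i$ at $b$ implies vanishing at $a$. ∎

*Proof of Theorem B.* Combine Propositions 3.1 and 4.3 with (F3). ∎

The next lemma exhibits the category at $a$ as the generic fibre of a formal deformation of the category at $b$.

**Lemma 4.4.** *For each $b\in\mathcal B$, there are an $A_\infty$ category $\mathcal A_t$ over $\Lambda[[t]]$, with free morphism modules of finite rank, and a $\mathbb C$-linear field embedding $\sigma:\Lambda((t))\to\Lambda$, such that*
$$\mathcal A_t/t=\mathcal A\otimes_{\mathrm{ev}_b}\Lambda,\qquad \mathcal A_t\otimes_\sigma\Lambda=\mathcal A\otimes_{\mathrm{ev}_a}\Lambda .$$

*Proof.* Define $\iota:R\to\Lambda[[t]]$ by $z^\gamma\mapsto q^{b(\gamma)}e^{\gamma t}$. The coefficient of each power of $t$ converges in $\Lambda$, and $\iota$ reduces to $\mathrm{ev}_b$ at $t=0$.

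Suppose $\iota(\sum c_\gamma z^\gamma)=0$. For each real $r$ and each $k\geq0$, the finite sum $\sum_{b(\gamma)=r}c_\gamma\gamma^k$ vanishes. By the Vandermonde determinant, all $c_\gamma$ vanish. So $\iota$ is injective. Put $\mathcal A_t=\mathcal A\otimes_\iota\Lambda[[t]]$.

Let $F\subset\operatorname{Frac}R$ be the field generated over $\mathbb C$ by the countably many structure constants of $\mathcal A$. It embeds in $\Lambda$ by $\mathrm{ev}_a$, and in $\Lambda((t))$ by $\iota$. The field $\Lambda((t))$ has the cardinality of the continuum. The field $\Lambda$ is algebraically closed, and its transcendence degree over $F$ is that of the continuum. Hence there is an embedding $\sigma$ with $\sigma\circ\iota=\mathrm{ev}_a$ on $F$. ∎

## 5. Deforming the mirror

Let $k$ be an algebraically closed field of characteristic zero.

**Proposition 5.1.** *Let $Y'$ be a K3 surface over $k$, and let $P\subset\operatorname{Pic}Y'$ be a primitive sublattice of rank $\rho$ containing an ample class. Let $E_1,\dots,E_n$ be spherical objects on $Y'$ such that:*

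*(i) each $c_1(E_i)$ lies in $P$, and the Mukai vectors $v(E_i)$ span a lattice of rank $\rho+2$;*

*(ii) for some $m\le n$, the functor $\Phi=T_{E_1}\cdots T_{E_m}$ satisfies $\operatorname{Hom}^0(G,\Phi^dG)=0$ for each $G\in D^b\mathrm{Coh}(Y')$ and $d\gg0$.*

*Let $\mathcal A_t$ be an $A_\infty$ category over $k[[t]]$, with free morphism modules of finite rank, whose reduction modulo $t$ is quasi-isomorphic to the full subcategory on the $E_i$.*

*Then there are a smooth projective deformation $\mathcal Y$ of $Y'$ over $k[[t]]$, to which $P$ extends, and perfect complexes $\mathcal E_i$ lifting the $E_i$, whose full subcategory is quasi-isomorphic to $\mathcal A_t$. The $\mathcal E_i$ split-generate the derived category of every geometric generic fibre.*

*Proof.* By (ii) and (F3), the $E_i$ split-generate $D^b\mathrm{Coh}(Y')$. Let $A$ be a minimal model of their full subcategory. Let $\mathfrak g$ be the dg Lie algebra of Hochschild cochains of $A$ of length at least one, shifted by one. Its Maurer–Cartan elements are the deformations of $A$ without curvature, and gauge equivalent elements give isomorphic deformations.

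Split off the contractible summands of the morphism complexes of $\mathcal A_t$ and apply homological perturbation. This represents $\mathcal A_t$ by a Maurer–Cartan element $\alpha\in t\,\mathfrak g^1[[t]]$.

**Step 1: a geometric family.** The deformations of $Y'$ to which $P$ extends have a universal base $S=k[[x_1,\dots,x_{20-\rho}]]$. Its tangent space is $\Theta=P^\perp\subset H^1(T_{Y'})$. Since $P$ contains an ample class, the universal family algebraises to a smooth projective scheme $\mathcal Y_S$ over $S$; see [H2, Chapter 9].

The obstruction to lifting $E_i$ over a small extension lies in $\operatorname{Ext}^2(E_i,E_i)$. Its trace is the obstruction to lifting $\det E_i$ ([HT], [La]), which vanishes because $c_1(E_i)\in P$. The trace $\operatorname{Ext}^2(E_i,E_i)\to H^2(\mathcal O)$ is an isomorphism. So $E_i$ lifts to all orders. By [Li, Proposition 3.6.1], it lifts to a perfect complex on $\mathcal Y_S$.

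The derived morphism complexes between these lifts are perfect over $S$ and commute with base change. Homological perturbation, applied to a cofibrant dg model, gives a Maurer–Cartan element $\beta\in\mathfrak g^1\hat\otimes\,\mathfrak m_S$. Its linear term defines a map
$$\mathrm{KS}:\Theta\to H^1(\mathfrak g).$$

**Step 2: $\dim H^1(\mathfrak g)\le20-\rho$.** Projection to length-zero cochains gives an exact sequence
$$0=\bigoplus_i\operatorname{Ext}^1(E_i,E_i)\to H^1(\mathfrak g)\to HH^2(A)\to\bigoplus_i\operatorname{Ext}^2(E_i,E_i).$$
By Morita invariance, $HH^2(A)=HH^2(Y')$, which has dimension 22. Serre duality identifies its dual with $HH_0(Y')$. Under this identification, the functional $HH^2(Y')\to\operatorname{Ext}^2(E_i,E_i)\cong k$ is the Chern character of $E_i$ ([CW], [C, Theorem 4.5]). By (i), these Chern characters span a space of dimension $\rho+2$. So the kernel has dimension at most $20-\rho$.

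**Step 3: $\mathrm{KS}$ is injective.** Let $\xi\in\Theta$ have $\mathrm{KS}(\xi)=0$, and let $Y_\xi$ be the corresponding deformation over $k[\epsilon]$. The lifts of the $E_i$ compactly generate $D_{qc}(Y_\xi)$. Indeed, an object right orthogonal to them has derived restriction to $Y'$ right orthogonal to the $E_i$. That restriction is zero, so the object is zero. The same holds for the trivial deformation $Y'[\epsilon]$.

Since $\mathrm{KS}(\xi)=0$, the two generating subcategories are quasi-isomorphic over $k[\epsilon]$, by a map reducing to the identity. This gives a $k[\epsilon]$-linear dg equivalence $D_{qc}(Y'[\epsilon])\simeq D_{qc}(Y_\xi)$ reducing to the identity. By [T, Theorem 8.9], it has a kernel $\mathcal K$, whose derived reduction is $\mathcal O_\Delta$.

Thus $\mathcal K$ is a $k[\epsilon]$-flat sheaf supported on the diagonal, and it is locally free of rank one over each of the two structure sheaves. The action map
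$$\mathcal O_{Y'[\epsilon]}\to\mathcal End_{\mathcal O_{Y_\xi}}(\mathcal K)=\mathcal O_{Y_\xi}$$
is an isomorphism of deformations. Hence $\xi=0$.

**Step 4: versality.** By Steps 2 and 3, $\mathrm{KS}$ is bijective. We argue as in [S1, Lemma 3.9]. Suppose that a local homomorphism $f:S\to k[[t]]$ satisfies $\alpha\equiv f(\beta)\pmod{t^d}$. This holds for $d=1$ with $f(x_j)=0$.

The Maurer–Cartan equation shows that the $t^d$ coefficient of $\alpha-f(\beta)$ is a cocycle. It is therefore the linear term of $\beta$ evaluated on some $\xi\in\Theta$, plus the coboundary of some $g\in\mathfrak g^0$. Add $\xi_jt^d$ to $f(x_j)$, and apply the gauge transformation $\exp(-t^dg)$ to $\alpha$. The congruence now holds modulo $t^{d+1}$.

The process converges $t$-adically. Define $\mathcal Y$ and $\mathcal E_i$ by pulling back along the limiting $f$. Their full subcategory is quasi-isomorphic to $\mathcal A_t$.

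**Step 5: generation.** Let $\mathcal O(1)$ be relatively very ample on $\mathcal Y$, and put $\mathcal G=\mathcal O\oplus\mathcal O(1)\oplus\mathcal O(2)$. It split-generates the derived category of each geometric fibre [O, Theorem 4]. Twists commute with base change, and
$$R\operatorname{Hom}\big(\mathcal G,(T_{\mathcal E_1}\cdots T_{\mathcal E_m})^d\mathcal G\big)$$
is a perfect complex over $k[[t]]$. For large $d$, its special fibre has no $H^0$, by (ii). By semicontinuity, neither does its generic fibre. By (F3), on every geometric generic fibre the $\mathcal E_i$ split-generate $\mathcal G$, and hence the whole derived category. ∎

## 6. Proof of Theorem A

We first record two standard facts.

For any polarisation of a K3 surface $Y$ over $\Lambda$, the number $m(Y)$ is the dimension of the closure of its point in the coarse moduli scheme of polarised K3 surfaces over $\mathbb C$. The Picard rank of $Y$ depends only on that point. Both statements hold because the Picard group of a K3 surface does not change under extension of algebraically closed fields.

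**Lemma 6.1.** *Let $Y$ be a projective K3 surface over $\Lambda$, and let $N(Y)=U'\oplus P'$ be an orthogonal decomposition with $U'\cong U$. Let $h\in P'$ have positive square and be orthogonal to no root of $P'$. There is a Fourier–Mukai equivalence from $Y$ to a K3 surface $Y''$ that takes $U'$ to $H^0\oplus H^4$, takes $P'$ to $\operatorname{Pic}Y''$, and takes one of $\pm h$ to an ample class. Moreover $m(Y'')=m(Y)$.*

*Proof.* As an abstract field $\Lambda\cong\mathbb C$, so the theory of Mukai and Orlov applies [H1, §§10.2–10.3]. Let $e,f$ be an isotropic basis of $U'$. Using line bundles, $T_{\mathcal O}$ and the shift, make the rank of $e$ positive. Since $e\cdot f=\pm1$, the moduli space of stable sheaves with vector $e$, for a generic polarisation, is a fine moduli space and a K3 surface $Y''$.

The resulting equivalence takes $e$ to the point class. After tensoring by a line bundle, it takes $U'$ to $H^0\oplus H^4$. The twists $T_{\mathcal O_C(-1)}$, for $(-2)$-curves $C$, realise the Weyl group of $\operatorname{Pic}Y''$. So they move one of $\pm h$ into the ample cone.

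Each of two derived equivalent K3 surfaces is a moduli space of stable sheaves on the other. They therefore have the same algebraically closed fields of definition. ∎

We prove Theorem A by descending induction on $\rho$.

**The case $\rho=19$.** Rescaling $\omega$ amounts to a substitution $q\mapsto q^c$. So we may assume that $\kappa$ is primitive and integral, with $\kappa^2=2n$.

Extend the scalars in Theorem 2.1 to $\Lambda$. The result is a full subcategory of $D^\pi\mathcal F(X,\omega)$ containing all Lagrangian spheres. By Theorem B, its split closure is the whole category. This gives an equivalence with $D^b\mathrm{Coh}(Y)$, where $m(Y)=1$.

Both $N$ and $N(Y)$ are isometric to $U^2\oplus E_8(-1)^2\oplus\langle-2n\rangle$. This lattice is generated by roots, so classes of spheres generate $N$, by Proposition 3.1. By (F1),
$$\langle v(L),v(L')\rangle=[L]\cdot[L'] .$$
Hence the vectors $v(L)$ span a sublattice of full rank, and $[L]\mapsto v(L)$ is a well-defined isometric embedding $N\to N(Y)$. It is onto because the discriminants agree. Pairing with spheres shows that it sends $[K]$ to $v(K)$ for every brane $K$. Finally, Lemma 6.1 lets us arrange that $\operatorname{Pic}Y\cong P$.

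**The inductive step.** Let $\rho\le18$, so that $M$ has rank at least 2. The roots of $U\oplus P$ span it over $\mathbb Q$: if $e,f$ is a standard basis of $U$, use the roots $e-(1+D^2/2)f+D$ with $D\in P$.

By Proposition 3.1, we can choose spheres $L_1,\dots,L_n$ in general position whose classes span $N_{\mathbb Q}$, and such that $(L_1,\dots,L_m)$ is definite for some $m\le n$. They split-generate $D^\pi\mathcal F(X,\omega)$, by Proposition 4.3 and (F3). Apply Lemmas 4.1 and 4.2 to them.

*Choice of a nearby form.* Fix any constant $C\ge2$. The hyperplanes orthogonal to vectors $x\in M$ with $-C\le x^2<0$ are locally finite in the positive cone of $M_{\mathbb R}$. None contains $\kappa$, because $M\cap N=0$. On the other hand, every neighbourhood of $\kappa$ in $M_{\mathbb R}$ meets a rational hyperplane. Taking a very general point of such a hyperplane, we find $b\in\mathcal B$ with
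$$[\omega_b]^\perp\cap M=\mathbb Zc,\qquad c^2<-C .$$
The lattice $N'=[\omega_b]^\perp\cap H^2(X;\mathbb Z)$ is the primitive hull of $N\oplus\mathbb Zc$. It has the form $U\oplus P'$, where $P'$ has signature $(1,\rho)$ and contains $P$ primitively. By induction, $(X,\omega_b)$ has a mirror $Y'$, with $N(Y')=N'$ and $m(Y')=19-\rho$.

*The equivalence.* No root of $P'$ is orthogonal to $P$, since $c^2<-2$. So some $h\in P$ of positive square is orthogonal to no root of $P'$. By Lemma 6.1, we may assume that $U=H^0\oplus H^4$, that $P'=\operatorname{Pic}Y'$, and that $P$ contains an ample class.

Let $E_i$ be the mirror of $L_i$ on $Y'$. These objects are spherical and satisfy hypothesis (i) of Proposition 5.1. They satisfy hypothesis (ii) by Proposition 4.3, applied to $\omega_b$.

Apply Proposition 5.1, with $k=\Lambda$, to the category $\mathcal A_t$ of Lemma 4.4. Put
$$Y=\mathcal Y\otimes_\sigma\Lambda .$$
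The images of the $\mathcal E_i$ split-generate $D^b\mathrm{Coh}(Y)$. Their full subcategory is quasi-isomorphic to
$$\mathcal A_t\otimes_\sigma\Lambda=\mathcal A\otimes_{\mathrm{ev}_a}\Lambda,$$
which is the full subcategory of $\mathcal F(X,\omega)$ on the split-generators $L_i$. Therefore $D^\pi\mathcal F(X,\omega)\simeq D^b\mathrm{Coh}(Y)$.

*Property (a).* Specialisation of line bundles gives an isometric embedding $N(Y)\subset N(Y')=N'$. It takes $v(L_i)$ to $[L_i]$. Its image contains $N$, because $P$ extends to $\mathcal Y$.

Suppose the image is larger than $N$. Since $N$ is primitive of corank one in $N'$, the lattice $N(Y)$ then contains nonzero vectors orthogonal to all the $v(L_i)$. Each such vector is a multiple of $c$, so it has square less than $-C$.

But $N(Y)$, with its classes $v(L_i)$, is the numerical Grothendieck group of $D^\pi\mathcal F(X,\omega)$. It does not depend on $b$ or on $C$. Since $C$ was arbitrary, this is a contradiction. Thus $N(Y)=N$ and $\operatorname{Pic}Y=P$. Pairing with the $L_i$ shows that $v(K)=[K]$ for every brane $K$.

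*Property (b).* Polarise $\mathcal Y$ by an ample class in $P$. Since $\sigma$ is $\mathbb C$-linear, the moduli point of $Y'$ is a specialisation of that of $Y$. The two points differ, because the Picard ranks are $\rho+1$ and $\rho$. Hence
$$m(Y)\ge m(Y')+1=20-\rho .$$
The reverse inequality holds because $P$-polarised K3 surfaces have $20-\rho$ moduli. This completes the induction. ∎
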